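\documentclass[a4paper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\TreeEval}{\mathsf{TreeEval}}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\LogCFL}{\mathsf{LogCFL}}
\newcommand{\NSPACE}{\mathsf{NSPACE}}
\newcommand{\DTIME}{\mathsf{DTIME}}
\newcommand{\Bin}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Eval}{\textsc{Eval}}
\newcommand{\note}{\mathsf{note}}
\newcommand{\undo}{\mathsf{undo}}
\newcommand{\sel}{\mathrm{sel}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\tg}{tag}

\title{Tree Evaluation in Nearly Logarithmic\\ Nondeterministic Space}
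\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The tree evaluation problem was put forward by Cook, McKenzie, Wehr, Braverman,
and Santhanam as a polynomial-time problem that needs much more than
logarithmic space, and they conjectured that it lies outside $\NL$.
The best published upper bound, a refinement of the Cook--Mertz algorithm, is
space $O(\log n \cdot \log\log n / \log\log\log n)$.
We show that nondeterministic space $O(\log n \cdot (\log^* n)^3)$ is enough.
This does not refute the conjecture, but it shows that the conjecture can hold
only by a factor polynomial in the iterated logarithm.

Our algorithm guesses the values of nodes and has them verified later, without
storing them in the meantime. The main tool is a \emph{mask}: a way to write a
$b$-bit guess over memory that is already full, so that a tag of
$O(\log^* b \cdot \log\log^* b)$ bits exposes every wrong guess.

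As a consequence, a multitape Turing machine running in time $t$ can be
simulated in nondeterministic space $O(\sqrt t \cdot (\log^* t)^2)$, compared
with the deterministic space $O(\sqrt{t \log t})$ of Williams.
\end{abstract}

\newpage

\section{Introduction}
\label{s:intro}

An instance of tree evaluation is a complete binary tree of height $h$ with a
$b$-bit value at every leaf and a function
$\Bin^b \times \Bin^b \to \Bin^b$, given by its table, at every internal node.
The task is to find the value of the root.
Depth-first evaluation keeps one value per level, which takes $\Theta(\log^2 n)$
bits on inputs of length $n$ in the worst case.
Cook, McKenzie, Wehr, Braverman, and Santhanam~\cite{CMWBS} introduced the
problem as a way to separate $\NL$ from $\LogCFL$, and hence from $\mathsf P$,
and conjectured that it is not in $\NL$.
J.~Cook and Mertz~\cite{CM} later found an algorithm with space
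$O(\log n \cdot \log\log n)$. It is the basis of Williams's simulation of time
$t$ in space $O(\sqrt{t \log t})$~\cite{Williams}.
In both bounds the extra logarithmic factor has the same cause: every level of
the recursion keeps $\Theta(\log b)$ bits of its own.

This paper asks how much of that cost remains if the values of nodes can be
\emph{guessed} and only have to be \emph{verified}.
At first sight guessing does not help. Verification is a recursive call, and the
guess has to be kept somewhere until the call returns.
A short hash of the guess is not enough, because a nondeterministic machine sees
the hash function and can pick a wrong value with the right hash.

Our main result is that \textbf{tree evaluation is in nondeterministic space
$O(\log n \cdot (\log^* n)^3)$}. The proof has two parts.
\begin{itemize}
\item
We give an algorithm in which all levels of the recursion share four registers.
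A guess is written over the current content of a register by an injective map,
and is then forgotten. One recursive call before the write and one after it each
compute a short tag from the \emph{true} value. The tags agree only if the guess
was right. We call a family of maps and tags with this property a \emph{mask}.
\item
We construct masks for $b$-bit values whose registers have
$b \cdot (\log^* b)^{O(1)}$ bits and whose tags have $(\log^* b)^{O(1)}$ bits.
The tag only tests a small sample of an encoding of the guess.
A system of checksums prevents a wrong guess from being right on this sample.
These checksums need not be remembered, because it is enough to test that they
are small.
\end{itemize}
Through Williams's reduction, the result gives \textbf{a simulation of
deterministic time $t$ in nondeterministic space
$O(\sqrt t \cdot (\log^* t)^2)$}.
For instance, every language that a multitape Turing machine decides in time
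$n^2/(\log^* n)^4$ is context-sensitive.

We fall short of placing tree evaluation in $\NL$, so the conjecture
of~\cite{CMWBS} is not decided here. Section~\ref{s:disc} describes the
remaining gap.

\paragraph*{Related work.}

Cook et al.~\cite{CMWBS} study nondeterministic algorithms based on black--white
and fractional pebbling; these save a constant factor in space over depth-first
evaluation.
Computing in memory that is full, and restoring it afterwards, is the idea of
catalytic computation, due to Buhrman et al.~\cite{BCKLS}.
We take from Cook and Mertz~\cite{CM} the plan of sharing a constant number of
registers between all levels of the tree. We do not use their polynomial
interpolation.
Their bound has been refined to $O(\log n \cdot \log\log n/\log\log\log n)$; see
Goldreich~\cite{Goldreich}. We know of no better published bound for
nondeterministic machines.
Henzinger, Pyne, and Ragavan~\cite{HPR} use matching vectors to reach
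logarithmic free space, at the price of a larger catalytic tape.

Masks are close relatives of Ruzsa--Szemer\'edi graphs, that is, graphs made of
many large induced matchings~\cite{RS}, and of three-party
number-on-the-forehead protocols~\cite{CFL}.
Detecting a wrong step by a quantity that every error moves in the same
direction is an idea that goes back to Behrend~\cite{Behrend}.
In our terms, his construction corresponds to registers of $O(b)$ bits and tags
of $O(\log b)$ bits. The graphs of Fischer et al.~\cite{FLNRRS} correspond to
registers of $O(b \log b)$ bits and tags of $O(1)$ bits. We need to remove the
logarithm from both parameters at once.
Our construction also uses iterated concatenation of error-correcting
codes~\cite{Forney}.

\section{Tree evaluation and nondeterministic space}
\label{s:pre}

Logarithms are binary, and $\log^* b$ is the number of times the logarithm has
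to be applied to $b$ to reach a number at most $1$.

An \emph{instance} of height $h \ge 1$ with $b$-bit values is a complete binary
tree with $2^h$ leaves. Every leaf has a value in $\Bin^b$. Every internal node
$v$ has a function $f_v \colon \Bin^b \times \Bin^b \to \Bin^b$, and its value
is $f_v$ applied to the values of its children $v_1$ and $v_2$.
The instance has \emph{access cost} $\sigma$ if $h$, $b$, the values of leaves,
and the values $f_v(y_1,y_2)$ can be computed from the input in deterministic
space $\sigma$.
In the problem $\TreeEval$ the input lists all leaves and all tables. If its
length is $n$, then $h$, $b$, and $\sigma$ are all $O(\log n)$.

A nondeterministic machine \emph{computes} a value in space $S$ if all its runs
halt and use space at most $S$, at least one run does not reject, and every run
that does not reject outputs this value.
A machine that computes the value of the root also solves the decision version
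of $\TreeEval$, which asks if this value equals a given one.

\begin{remark}
\label{r:degree}
Trees of degree $d > 2$ reduce to binary ones. Replace each node by a binary
tree of height $\lceil \log d \rceil$ whose inner nodes concatenate their
arguments. The height becomes $O(h \log d)$, and values have $O(d b)$ bits.
If the functions are given by tables, both quantities are $O(\log n)$. So our
results also cover the version in~\cite{CMWBS} where $d$ is part of the input.
\end{remark}

We use the following explicit expanders.

\begin{proposition}[Gabber and Galil~\cite{GG}; see {\cite[Section~8]{HLW}}]
\label{p:expander}
For $m \ge 1$, consider the random walk on $\mathbb Z_m \times \mathbb Z_m$ that
applies one of the eight permutations
$(x \pm 2y, y)$, $(x \pm (2y+1), y)$, $(x, y \pm 2x)$, $(x, y \pm (2x+1))$,
chosen uniformly. Its transition matrix is symmetric, and on the orthogonal
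complement of the constant vectors its norm is at most $5\sqrt2/8 < 1$.
\end{proposition}

\section{Verifying guesses without storing them}
\label{s:masks}

In this section we define masks, show how to evaluate a tree with their help,
and then construct them.

\begin{definition}
A \emph{mask} for $b$-bit values, of \emph{length} $M$ and with $c$-bit
\emph{tags}, assigns to every $x \in \Bin^b$ a set $U_x \subseteq \Bin^M$, an
injective map $\pi_x \colon U_x \to \Bin^{M+3}$, and a map
$\beta_x \colon \Bin^{M+3} \to \Bin^c$, subject to two conditions:
\begin{description}
\item[(density)]
$|U_x| \ge 2^{M-1}$ for all $x$, and
\item[(separation)]
if $x \ne y$ and $\omega \in U_x \cap U_y$, then
$\beta_x(\pi_y(\omega)) \ne \beta_x(\pi_x(\omega))$.
\end{description}
A family of masks, one for each $b$, is \emph{explicit} if $M$, $c$, membership
in $U_x$, and the maps $\pi_x$ and $\beta_x$ are computable in deterministic
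space $O(M+b+c)$.
\end{definition}

Here $\omega$ is the old content of a register, $x$ is the true value, and $y$
is the guess. Both tags in the separation condition can be computed without
knowing $y$: one from the register before the write and the other from the
register after it. For an explicit mask, exhaustive search computes $\pi_x^{-1}$
within the same space bound.

\subsection{Using masks: evaluation with four registers}
\label{s:use}

\begin{theorem}
\label{th:use}
Suppose there is an explicit family of masks of length $M = M(b)$ with tags of
$c = c(b) \ge 1$ bits. Then the value of the root of an instance of height $h$,
with $b$-bit values and access cost $\sigma$, can be computed in
nondeterministic space $O(M + b + \sigma + h c)$.
\end{theorem}

\begin{proof}
We describe the machine and then check soundness, completeness, and space.

\paragraph*{The machine.}
There are two pairs of $M$-bit registers, whose initial content is guessed. The
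first pair \emph{belongs} to the nodes of even depth and the second pair to the
nodes of odd depth. We view a pair as a point of
$\mathbb Z_{2^M} \times \mathbb Z_{2^M}$.

The purpose of the recursive procedure $\Eval(v, \mathsf{op})$ is to perform the
operation $\mathsf{op}$ with the value of $v$ as its argument. If $v$ is a leaf,
it does so directly. Otherwise, let $R_1, R_2$ be the registers that belong to
$v$. The call has local variables $a_1, a_2 \in \Bin^c$ and
$e_1, e_2 \in \Bin^3$, and it passes the following operations to the child
$v_i$:
\begin{description}
\item[$\note_i(x)$:]
reject unless $R_i \in U_x$; set $a_i := \beta_x(\pi_x(R_i))$.
\item[$\undo_i(x)$:]
reject unless the concatenation $R_i e_i$ lies in $\pi_x(U_x)$ and
$\beta_x(R_i e_i) = a_i$; set $R_i := \pi_x^{-1}(R_i e_i)$.
\end{description}
The call proceeds as follows.
\begin{enumerate}
\item
Guess a \emph{walk}, that is, a sequence of permutations from
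Proposition~\ref{p:expander}. Record it and apply it to $(R_1, R_2)$.
\item
Call $\Eval(v_1, \note_1)$ and then $\Eval(v_2, \note_2)$.
\item
Guess $y_1, y_2 \in \Bin^b$. For $i = 1, 2$, reject unless $R_i \in U_{y_i}$,
and set $R_i e_i := \pi_{y_i}(R_i)$. Perform $\mathsf{op}(f_v(y_1, y_2))$. Erase
$y_1$ and $y_2$.
\item
Call $\Eval(v_1, \undo_1)$ and then $\Eval(v_2, \undo_2)$.
\item
Apply the inverse of the recorded walk to $(R_1, R_2)$.
\end{enumerate}
Note that $\mathsf{op}$ acts on the variables of the parent call and on the
other pair of registers. The operation passed to the root saves its argument,
which is output when the root call returns.
The machine rejects as soon as the walks recorded by all unfinished calls have
total length more than $C h$, where $C$ is a constant chosen below.

\paragraph*{Soundness.}
We claim that, whatever the registers contain at the start, an execution of
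$\Eval(v, \mathsf{op})$ that returns has the same net effect as performing
$\mathsf{op}$ on the true value of $v$.
This is clear for leaves. Assume it for $v_1$ and $v_2$, whose values are $x_1$
and $x_2$, and let $\omega_i$ be the content of $R_i$ after step~1.

By the inductive hypothesis, step~2 leaves all four registers unchanged, ensures
$\omega_i \in U_{x_i}$, and sets $a_i = \beta_{x_i}(\pi_{x_i}(\omega_i))$.
After step~3 we have $\omega_i \in U_{y_i}$ and
$R_i e_i = \pi_{y_i}(\omega_i)$.
The inductive hypothesis holds for all register contents, so it applies to
step~4 even if $\mathsf{op}$ was performed with a wrong argument. Hence
$\beta_{x_i}(\pi_{y_i}(\omega_i)) = a_i$, and separation gives $y_i = x_i$.
So $\mathsf{op}$ received the right argument, step~4 resets $R_i$ to $\omega_i$,
and step~5 restores the original content of $R_1$ and $R_2$.

\paragraph*{Completeness.}
Ignore the bound $Ch$ for the moment and consider the following random run. The
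initial content of the four registers is uniform. Step~3 always guesses the true
values $x_1, x_2$. Step~1 takes fresh uniformly random steps until
$(R_1, R_2) \in U_{x_1} \times U_{x_2}$, which happens eventually with
probability~1. No test fails in such a run. We show that it respects the bound
$Ch$ with positive probability.

Let $A$ be the transition matrix of the walk and $\lambda = 5\sqrt2/8$. By
Proposition~\ref{p:expander}, $A = (1-\lambda) J + \lambda K$, where $J$ is the
orthogonal projection onto the constant vectors and $\|K\| \le 1$. Let $P$ be
the coordinate projection onto the complement of $U_{x_1} \times U_{x_2}$. This
complement has density at most $3/4$, so
\[
\|P A P\| \le \tfrac34 (1-\lambda) + \lambda =: \rho < 1 .
\]
The operator that describes a walk stopping after exactly $m$ steps is
$(I-P)(AP)^m$, and its norm is at most $\rho^{m-1}$. The same bound holds when
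it acts on all four registers and leaves the other pair alone.

Fix a chain of $d \le h$ nested calls at internal nodes, starting with the root
call. There are $4^{d-1}$ such chains. For each call on the chain but the last,
also fix the strings $e_1, e_2$ produced in its step~3; this gives $64^{d-1}$
choices. By soundness, completed calls affect the registers only through their
operations. So, between the end of the walk of one call and the start of the
next call on the chain, the registers change only by maps $\pi_x$ and
$\pi_x^{-1}$, with fixed $x$ and fixed last three bits. Altogether this is a
fixed partial injective map, and the corresponding operator has norm at most
$1$.

The uniform distribution on a set of size $N$ has Euclidean norm $N^{-1/2}$, and
the sum of the entries of a vector is at most $N^{1/2}$ times its Euclidean
norm. Hence the probability that the chosen strings occur and the walks on the
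chain have lengths $m_1, \ldots, m_d$ is at most $\prod_i \rho^{m_i - 1}$.
We sum over $d$, over all choices, and over all lengths with $\sum_i m_i > Ch$.
The probability that the bound is ever exceeded is at most
\[
256^{h} \cdot \rho^{Ch/2} \cdot \Bigl( \sum_{m \ge 0} \rho^{m/2-1} \Bigr)^{h},
\]
which is less than $1$ if $C$ is a large enough absolute constant.

\paragraph*{Space.}
The registers take $4M$ bits. Each unfinished call holds $O(c)$ bits besides its
walk, and the walks take $O(h)$ bits in total. Step~3 and the operations need
$O(M+b+c+\sigma)$ bits of scratch space. None of this space is in use across a
recursive call, so a single copy serves all levels.
\end{proof}

\subsection{Constructing masks: samples and checksums}
\label{s:build}

\begin{theorem}
\label{th:build}
There is an explicit family of masks of length $M = O(b\, s^2 \log s)$ with tags
of $c = O(s \log s)$ bits, where $s = \max(2, \log^* b)$.
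\end{theorem}

Here is the idea. We read the old content of the register as a random seed. The
seed provides many points on a circle and selects a small sample of them. A
guess pushes every unselected point slightly, in a direction that it dictates.
It pulls every selected point the other way, far enough for the point to be
uniformly distributed overall.
A checksum that depends on the true value measures the resulting movement.
If the guess is wrong at many points but right on the sample, the pushes and the
pulls do not cancel, and the checksum is unusually large. So a wrong guess with
small checksums must also be wrong on the sample.

A point has to be stored with many digits. To avoid waste, it serves many bits
of the guess, one at each scale. The argument above then applies only to the
coarsest scale with an error. We therefore spread this error over the sampled
point with a code, and sample again. Each round takes the logarithm of the
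number of scales. At the end one scale is left, and its checksum, rounded
coarsely, is the tag.

The codes come from the following form of the Gilbert--Varshamov bound, proved
in Appendix~\ref{app:code}.

\begin{lemma}
\label{l:code}
Let $g \ge 1$, $s \ge 2$, and $\kappa = g + \lceil g/s \rceil$. There is a map
$\Bin^g \to \Bin^\kappa$, computable in space $O(g + \log s)$, under which any
two distinct words have images at Hamming distance at least $\kappa/(25 s^2)$.
\end{lemma}

\paragraph*{Parameters.}
By padding, we may assume that $b$ is a sufficiently large power of two. Put
$\delta = 1/(25 s^2)$, let $\gamma$ be the largest power of two with
$4\gamma \le (\delta/10)^{s+1}$, and put $G = \gamma^{-2}$. Then
\[
\gamma \le 10^{-3(s+1)}
\qquad\text{and}\qquad
\log G = O(s \log s).
\]
Let $k_0 = b$, and let $k_\ell$ be the largest power of two not exceeding
$\log k_{\ell-1}$. Stop at the first index $r$ with $k_r \le G$, and put
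$k_{r+1} = 1$. As $b$ is large, $1 \le r \le s$. For $0 \le \ell \le r$ define
\[
g_\ell = k_\ell / k_{\ell+1}, \qquad
\kappa_\ell = g_\ell + \lceil g_\ell/s \rceil, \qquad
D_0 = 1, \qquad D_{\ell+1} = \kappa_\ell D_\ell .
\]
We always have $\kappa_\ell \le 2 g_\ell$. For $\ell < r$ we have
$g_\ell \ge G/\log G \ge s$, and so $\kappa_\ell \le (1+2/s) g_\ell$. Therefore
\begin{equation}
\label{eq:size}
D_\ell k_\ell \le 2 e^2 b \qquad\text{for all } \ell \le r+1 .
\end{equation}

Next come the sampling rates $1/T_\ell$. Put $F_0 = 1$. For $1 \le \ell \le r$,
choose a power of two $T_\ell \ge 1$ such that
$F_\ell := \kappa_{\ell-1} F_{\ell-1} / T_\ell^2$ satisfies
\begin{equation}
\label{eq:F}
(G k_\ell)^8 \le F_\ell < 4 (G k_\ell)^8 .
\end{equation}
This is possible for $\ell = 1$ because
$\kappa_0 \ge b/\log b \ge (G \log b)^8$, and for $\ell > 1$ because
$F_{\ell-1} \ge (G k_\ell)^8$. Since $k_{\ell-1} > G$, we have
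$T_\ell^2 \le 8 k_{\ell-1}^{17}$, and thus
\begin{equation}
\label{eq:T}
\log T_\ell = O(\log k_{\ell-1}) = O(k_\ell).
\end{equation}
Put $T_{r+1} = 1$, $N_1 = D_1$, and
$N_{\ell+1} = \kappa_\ell N_\ell / T_\ell$. Induction gives
\begin{equation}
\label{eq:N}
N_\ell / T_\ell = \sqrt{D_\ell F_\ell} \quad (1 \le \ell \le r),
\qquad\text{and hence}\qquad
N_{r+1} \ge \sqrt{D_{r+1}} .
\end{equation}
Finally, for $1 \le \ell \le r+1$ define the powers of two
\[
\eta_\ell = \frac{1}{G k_\ell}, \qquad
\eps_\ell =
\begin{cases}
\eta_\ell^2 / T_\ell & \text{if } \ell \le r,\\
G^{-11} & \text{if } \ell = r+1,
\end{cases}
\qquad
\mu_\ell = \eps_\ell\, \eta_\ell\, G^{-k_\ell} .
\]
We omit the subscript $\ell$ when the level is clear.

\paragraph*{Encoding a value.}
Consider a tree of \emph{positions} with levels $0, \ldots, r+1$, in which each
position of level $\ell \le r$ has $\kappa_\ell$ children. (It is unrelated to
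the tree being evaluated.) Level $\ell$ has $D_\ell$ positions.

A value $x$ gives each position $i$ of level $\ell$ a sequence of $k_\ell$ bits,
which we write as signs $x_{i,1}, \ldots, x_{i,k_\ell} \in \{-1,+1\}$. The $j$th
bits of all positions of a level form \emph{plane} $j$ of that level. The root
gets $x$ itself. The bits of a position of level $\ell \le r$ are cut into
$k_{\ell+1}$ consecutive blocks of length $g_\ell$. The $j$th block is encoded
by Lemma~\ref{l:code}, and the $\kappa_\ell$ bits of the codeword become the
$j$th bits of the children.

\paragraph*{Seeds.}
A \emph{seed} $\omega$ gives each position $i$ of level $\ell \ge 1$ a number
$u_i \in [0,1)$ that is a multiple of $\eps_\ell \mu_\ell$, and a \emph{coin} in
$\{0, \ldots, T_\ell - 1\}$. By~\eqref{eq:T} this takes $O(k_\ell \log G)$ bits
per position. By~\eqref{eq:size}, seeds can thus be identified with all binary
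strings of some length
\[
M = O(b\, s \log G) = O(b\, s^2 \log s).
\]
The root is \emph{selected}. A position is \emph{active} if its parent is
selected. An active position of level at most $r$ is selected if its coin is
$0$, and no other positions are selected. For a uniform seed, the expected
number of active positions on level $\ell$ is $N_\ell$. For a position $i$ of
level $\ell \ge 1$, put
\[
\theta_i =
\begin{cases}
0 & \text{if $i$ is not active,}\\
\eps & \text{if $i$ is active but not selected,}\\
-(T-1)\,\eps & \text{if $i$ is selected.}
\end{cases}
\]
Note that $|\theta_i| \le \eta^2$. On levels $\ell \le r$, the expectation of
$\theta_i$ given that $i$ is active is $0$.

\paragraph*{Moving the points.}
Fix a level $\ell \ge 1$. Let $\Lambda \colon \mathbb R \to [-1,1]$ be the
trapezoidal wave that rises linearly from $-1$ to $1$ on $[0, \eta/2]$, equals
$1$ on $[\eta/2, 1/2]$, and satisfies $\Lambda(z + 1/2) = -\Lambda(z)$. It has
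period $1$ and Lipschitz constant $4/\eta$. Its \emph{ramps} are the intervals
$[m/2, m/2 + \eta/2)$ for $m \in \mathbb Z$; outside them $|\Lambda| = 1$. The
primitive
\[
\Gamma(z) = \int_0^z \Lambda - \frac12 \int_0^{1/2} \Lambda
\]
satisfies $\Gamma(z + 1/2) = -\Gamma(z)$ and $|\Gamma| \le 1$.

For a value $x$ and a position $i$ of this level, define
\[
a_{x,i}(z) = \sum_{j=1}^{k} x_{i,j}\, G^{-j} \Lambda(G^j z),
\qquad
\varphi_{x,i}(z) = z - \theta_i\, a_{x,i}(z).
\]
Writing $a'_{x,i}$ for the right derivative, we have
\begin{equation}
\label{eq:slope}
|a'_{x,i}| \le 4k/\eta
\qquad\text{and}\qquad
|\theta_i\, a'_{x,i}| \le 4 k \eta \le 1/2 .
\end{equation}
So $\varphi_{x,i}$ is an increasing bijection of $\mathbb R$ with slopes in
$[1/2, 3/2]$, and it commutes with adding $1$.
Let $z_i$ be $\varphi_{x,i}^{-1}(u_i)$, rounded down to a multiple of $\mu$ and
reduced modulo $1$. The numbers $z_i$ of all positions on levels
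$1, \ldots, r+1$ form the \emph{image} $Z(x, \omega)$. We identify the tuples of
this format with all binary strings of some length $M' \le M$.

Let $p_x(z) = 2^{M'} \Pr_\omega[Z(x,\omega) = z]$ be the density of the image of
a uniform seed. The first lemma says that this density is not far from constant.
The proof is a second-moment computation of the kind that is standard for
planted distributions.

\begin{lemma}
\label{l:uniform}
For every $x$ and uniform $z \in \Bin^{M'}$, we have $\E\, p_x(z)^2 \le 2$.
\end{lemma}

\begin{proof}
The breakpoints of $a_{x,i}$ are multiples of $\mu$. If $z$ is a multiple of
$\mu$, then so is $a_{x,i}(z)$, and hence $\varphi_{x,i}(z)$ is a multiple of
$\eps\mu$. So, given the coins, the probability that $z_i = z$ is exactly
\begin{equation}
\label{eq:density}
\varphi_{x,i}(z+\mu) - \varphi_{x,i}(z)
= \mu \bigl(1 - \theta_i\, a'_{x,i}(z)\bigr),
\end{equation}
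and the $z_i$ are independent. Thus
$p_x(z) = \E_{\text{coins}} \prod_i (1 - \theta_i a'_{x,i}(z_i))$.
The function $a'_{x,i}$ has mean $0$, because $a_{x,i}$ is periodic. Let $\nu_i$
be its mean square. If $\theta$ and $\tilde\theta$ come from two independent
sets of coins, then
\[
\E\, p_x(z)^2 = \E \prod_i \bigl(1 + \theta_i \tilde\theta_i \nu_i\bigr).
\]

Let $H_i$ be the expectation of the part of this product that comes from the
subtree of $i$, given that $i$ is active for both sets of coins. On level $r+1$
we have $1 \le H_i = 1 + \eps^2 \nu_i \le 1 + 16 G^{-20}$. On the other levels
$\E\, \theta_i \tilde\theta_i = 0$, and the proper descendants of $i$ contribute
the factor $1$ unless $i$ is selected both times. Hence
\[
H_i = 1 + T^{-2} \bigl(1 + (T-1)^2 \eps^2 \nu_i\bigr)
\Bigl( \prod_{i' \text{ child of } i} H_{i'} - 1 \Bigr),
\]
where $(T-1)^2 \eps^2 \nu_i \le 1/4$ by~\eqref{eq:slope}. In particular all
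$H_i \ge 1$.

Let $q_\ell$ be $\kappa_\ell$ times the maximum of $H_i - 1$ on level $\ell+1$.
Then $q_r \le 32 G^{-19}$. If $1 \le \ell \le r$ and $q_\ell \le 1$, then
$e^{q_\ell} - 1 \le 2 q_\ell$, so
\[
q_{\ell-1} \le 3\, \kappa_{\ell-1} T_\ell^{-2}\, q_\ell
= 3\, (F_\ell / F_{\ell-1})\, q_\ell .
\]
We have $F_\ell \ge 1$, $F_r \le 4 G^{16}$, and $3^r \le G$. Downward induction
now gives
$q_\ell \le 3^{r-\ell} (F_r/F_\ell)\, q_r \le 128/G^2$ for all $\ell$.
Finally, $\E\, p_x(z)^2$ is the product of the $H_i$ on level $1$, which is at
most $e^{q_0} \le 2$.
\end{proof}

\paragraph*{Checksums and tags.}
For a value $x$ and $z \in \Bin^{M'}$, the \emph{checksum} of plane $j$ on level
$\ell \ge 1$ is
\[
\Psi_{\ell,j}(x,z) = \sum_{i \text{ on level } \ell} x_{i,j}\, \Gamma(G^j z_i).
\]
It is \emph{small} if its absolute value is at most $G k_\ell \sqrt{D_\ell}$.
Put $\tg_x(z) = \bot$ if some checksum is not small, and otherwise
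\[
\tg_x(z) =
\left\lfloor \frac{\Psi_{r+1,1}(x,z)}{\gamma\, \eps_{r+1} N_{r+1}} \right\rfloor .
\]
By~\eqref{eq:N}, this integer has absolute value at most $G^{13}$. So a tag has
$O(\log G)$ bits.

Given $x$ and $\omega$, let $z = Z(x,\omega)$. Call an active position $i$
\emph{steep} if $G^j z_i$ lies in a ramp for some $j \le k$. Let $A_\ell$,
$A_\ell^{\sel}$, and $A_\ell^{\st}$ be the numbers of active, selected, and
steep positions on level $\ell$, and put
\[
Y_\ell = A_\ell^{\st} + 82 A_\ell / G + 8 T_\ell A_\ell^{\sel} / G .
\]
The seed $\omega$ is \emph{good} for $x$ if $\tg_x(z) \ne \bot$ and
$Y_\ell \le \gamma N_\ell$ for all $\ell = 1, \ldots, r+1$.

\begin{lemma}
\label{l:good}
For every $x$, at least $3/4$ of all seeds are good for $x$.
\end{lemma}

\begin{proof}
Suppose first that $z$ is uniform. The terms of a checksum are then independent
and bounded by $1$. They have mean $0$, since shifting $z_i$ by $G^{-j}/2$,
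which is a multiple of $\mu$, changes their sign. By Chebyshev's inequality,
\[
\Pr[\tg_x(z) = \bot] \le \sum_\ell k_\ell/(G k_\ell)^2 \le (s+1)/G^2 .
\]
By Lemma~\ref{l:uniform} and the Cauchy--Schwarz inequality, the same event has
probability at most $\sqrt{2(s+1)}/G \le 1/8$ for $z = Z(x,\omega)$.

For each $j$, the ramps cover an $\eta$ fraction of the possible values of
$z_i$. By~\eqref{eq:slope} and~\eqref{eq:density}, an active position is steep
with probability at most $2 k \eta = 2/G$. Hence
$\E\, Y_\ell \le 92 N_\ell/G = 92 \gamma^2 N_\ell$. By Markov's inequality, some
$Y_\ell$ exceeds $\gamma N_\ell$ with probability at most
$92 (s+1) \gamma \le 1/8$.
\end{proof}

The next lemma describes what a wrong guess does to a checksum.

\begin{lemma}
\label{l:drift}
Let $\omega$ be good for $x$. Suppose the encodings of $x$ and $y$ agree on
planes $1, \ldots, j-1$ of a level $\ell \ge 1$. Let $W$ and $W^{\sel}$ be the
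numbers of active and of selected positions $i$ on this level with
$y_{i,j} \ne x_{i,j}$. Then
\[
\Psi_{\ell,j}(x, Z(y,\omega)) - \Psi_{\ell,j}(x, Z(x,\omega))
\le \eps \bigl( -W + 5\, T\, W^{\sel} + \gamma N \bigr).
\]
\end{lemma}

\begin{proof}
Let $d_i$ be the contribution of position $i$ to the left-hand side. It is $0$
unless $i$ is active. For an active $i$, let
$\zeta = \varphi_{x,i}^{-1}(u_i)$ and $\zeta' = \varphi_{y,i}^{-1}(u_i)$ be the
two points before rounding. Let $w = 1$ if $y_{i,j} \ne x_{i,j}$ and $w = 0$
otherwise. We have
\[
\varphi_{y,i}(\zeta') - \varphi_{y,i}(\zeta)
= \varphi_{x,i}(\zeta) - \varphi_{y,i}(\zeta)
= \theta_i \bigl(a_{y,i}(\zeta) - a_{x,i}(\zeta)\bigr).
\]
The slopes of $\varphi_{y,i}$ lie in $[1/2, 3/2]$, and the planes before $j$
cancel on the right. So
\[
\Delta := G^j (\zeta' - \zeta)
= \alpha\, \theta_i \bigl( -2 w\, x_{i,j}\, \Lambda(G^j \zeta) + \xi \bigr)
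\]
for some $\alpha \in [2/3, 2]$ and some $\xi$ with
$|\xi| \le 2 \sum_{m \ge 1} G^{-m} \le 4/G$.
Rounding changes each of the two values of $\Gamma$ by at most
$G^k \mu \le \eps/G$. Hence
\[
d_i \le x_{i,j} \bigl( \Gamma(G^j\zeta + \Delta) - \Gamma(G^j\zeta) \bigr)
+ 2\eps/G .
\]
There are two cases.
\begin{itemize}
\item
If $i$ is selected, then $|\theta_i| \le T\eps$. As $\Gamma$ is $1$-Lipschitz,
\[
d_i \le T \eps\, (4 w + 8/G) + 2\eps/G .
\]
\item
If $i$ is not selected, then $\theta_i = \eps$ and $|\Delta| \le 6\eps$. The
increment of $\Gamma$ differs from $\Lambda(G^j\zeta)\,\Delta$ by at most
$(2/\eta)\Delta^2 \le 72 \eps^2/\eta \le 72 \eps/G$. So
\[
d_i \le -\eps\, w\, \Lambda(G^j \zeta)^2 + 82\,\eps/G .
\]
Rounding $\zeta$ down to a multiple of $\mu$ does not change whether $G^j\zeta$
lies in a ramp. Thus $\Lambda(G^j\zeta)^2 = 1$ unless $i$ is steep.
\end{itemize}
Summing over all active positions, we get
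\[
\sum_i d_i
\le -\eps\,(W - W^{\sel} - A^{\st}) + 4 T \eps\, W^{\sel}
+ 82\,\eps A/G + 8 T \eps A^{\sel}/G .
\]
This is at most $\eps(-W + 5 T W^{\sel} + Y_\ell)$, and $Y_\ell \le \gamma N$.
\end{proof}

\begin{lemma}
\label{l:separate}
If $\omega$ is good for $x$ and $y \ne x$, then
$\tg_x(Z(y,\omega)) \ne \tg_x(Z(x,\omega))$.
\end{lemma}

\begin{proof}
The second tag is not $\bot$, so we may assume that the first is not $\bot$
either. Then all checksums of both images with respect to $x$ are small.

Let $j_0$ be the first bit in which $x$ and $y$ differ, and put
$j_{\ell+1} = \lceil j_\ell / g_\ell \rceil$. By induction on $\ell$, the
encodings of $x$ and $y$ agree on the planes of level $\ell$ before $j_\ell$.
Call a position of level $\ell$ \emph{wrong} if its two bits in plane $j_\ell$
differ. The root is wrong. By Lemma~\ref{l:code}, a wrong position of level
$\ell \le r$ has at least $\delta \kappa_\ell$ wrong children.

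Let $W_\ell$ and $W_\ell^{\sel}$ count the wrong active and the wrong selected
positions of level $\ell$. We claim that
\begin{equation}
\label{eq:wrong}
W_\ell \ge (\delta/10)^{\ell} N_\ell \ge 4 \gamma N_\ell
\qquad (1 \le \ell \le r+1).
\end{equation}
The second inequality holds by the choice of $\gamma$. The first holds for
$\ell = 1$, because $W_1 \ge \delta \kappa_0 = \delta N_1$. Suppose it holds for
some $\ell \le r$. By~\eqref{eq:F} and~\eqref{eq:N},
\[
\gamma\, \eps_\ell N_\ell = \gamma\, \eta_\ell^2 \sqrt{D_\ell F_\ell}
\ge \gamma\, (G k_\ell)^2 \sqrt{D_\ell} \ge 2 G k_\ell \sqrt{D_\ell} .
\]
So two small checksums on this level differ by at most $\gamma \eps_\ell N_\ell$.
Lemma~\ref{l:drift} now yields
$5 T_\ell W_\ell^{\sel} \ge W_\ell - 2\gamma N_\ell \ge W_\ell/2$. Therefore
\[
W_{\ell+1} \ge \delta \kappa_\ell W_\ell^{\sel}
\ge \frac{\delta}{10} \cdot \frac{\kappa_\ell W_\ell}{T_\ell}
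\ge (\delta/10)^{\ell+1} N_{\ell+1},
\]
which proves~\eqref{eq:wrong}.

No position of level $r+1$ is selected. By Lemma~\ref{l:drift}
and~\eqref{eq:wrong}, the checksum $\Psi_{r+1,1}$ of $Z(y,\omega)$ is less than
that of $Z(x,\omega)$ by at least $3\gamma\, \eps_{r+1} N_{r+1}$. So the tags
differ.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:build}]
Let $U_x$ be the set of seeds $\omega$ that are good for $x$ and satisfy
$p_x(Z(x,\omega)) \le 8$. For such a seed, at most $2^{M-M'+3}$ seeds have the
same image under $Z(x,\cdot)$. Let $\pi_x(\omega)$ be $Z(x,\omega)$ followed by
the lexicographic rank of $\omega$ among these seeds, written with $M-M'+3$
bits. This is an injective map to $\Bin^{M+3}$. Let $\beta_x$ apply $\tg_x$ to
the first $M'$ bits of its argument. The bounds on $M$ and $c$ were noted above.

\paragraph*{Density.}
By Lemma~\ref{l:uniform},
$\E_\omega\, p_x(Z(x,\omega)) = \E_z\, p_x(z)^2 \le 2$. So at most a quarter of
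the seeds violate $p_x(Z(x,\omega)) \le 8$. By Lemma~\ref{l:good}, at most
another quarter are not good.

\paragraph*{Separation.}
This is Lemma~\ref{l:separate}.

\paragraph*{Explicitness.}
The encoding of $x$ has $O(b s)$ bits in total and is computed level by level
with Lemma~\ref{l:code}. All other quantities are dyadic rationals with $O(M)$
bits. The number $z_i$ is found by searching for the multiple $z$ of $\mu$ with
$\varphi_{x,i}(z) \le u_i < \varphi_{x,i}(z+\mu)$. So images, tags, and goodness
are computable in space $O(M)$. The density $p_x$ and the rank are obtained by
running through all seeds, again in space $O(M)$.
\end{proof}

\begin{remark}
The sample is not secret from the guessing machine, which may choose $y$ after
seeing $\omega$. Lemma~\ref{l:separate} covers every such choice.
It is only the \emph{image} that conceals the sample. This is what keeps the
image nearly uniform, and lets $\pi_x$ add just three bits to the register.
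\end{remark}

\section{Complexity implications}
\label{s:sowhat}

\paragraph*{Tree evaluation.}
Theorems~\ref{th:use} and~\ref{th:build} together give our main result.

\begin{theorem}
\label{th:main}
The value of the root of an instance of height $h$, with $b$-bit values and
access cost $\sigma$, can be computed in nondeterministic space
\[
O\bigl( (h + b s)\, s \log s + \sigma \bigr),
\qquad s = \max(2, \log^* b).
\]
In particular, $\TreeEval \in \NSPACE(\log n \cdot (\log^* n)^3)$.
\end{theorem}

Cook et al.~\cite{CMWBS} proposed to attack their conjecture through lower bounds
on nondeterministic branching programs. By Theorem~\ref{th:main}, tree
evaluation has such programs of size $n^{O((\log^* n)^3)}$. So no lower bound of
the form $n^{\Omega(\log\log\cdots\log n)}$ holds, for any fixed number of
logarithms.

\paragraph*{Time versus nondeterministic space.}
Let $\DTIME(t)$ refer to multitape Turing machines. The following reduction is
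due to Williams~\cite{Williams}. For completeness, Appendix~\ref{app:tm} proves
it in the form we need.

\begin{claim}
\label{c:tm}
Fix a deterministic multitape Turing machine. Suppose it halts on a given input
within $t$ steps, and let $\log t \le b \le t$. Every string $w$ of a suitable
length $O(t/b)$ determines a tree evaluation instance of height $O(t/b)$, with
$O(b)$-bit values and access cost $O(b + t/b)$. The value of the root is either
a failure symbol or contains the state in which the machine halts. For at least
one $w$ it is not the failure symbol.
\end{claim}

\begin{theorem}
\label{th:time}
Let $t(n) \ge n$ be computable in space $O(\sqrt{t(n)})$. Then
\[
\DTIME(t) \subseteq \NSPACE\bigl( \sqrt t \cdot (\log^* t)^2 \bigr).
\]
\end{theorem}

\begin{proof}
Let $s = \log^* t$ and $b = \lceil \sqrt{t/s}\, \rceil$. Guess the string $w$ of
Claim~\ref{c:tm}, compute the value of the root by Theorem~\ref{th:main}, and
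accept if it contains an accepting state. The space used is
$O((t/b + b s)\, s \log s) = O(\sqrt t \cdot s^{3/2} \log s)$.
\end{proof}

The context-sensitive languages are exactly those in
$\NSPACE(n)$~\cite{Kuroda}. So they include all of
$\DTIME(n^2/(\log^* n)^4)$.

\section{Discussion: The remaining gap to \texorpdfstring{$\NL$}{NL}}
\label{s:disc}

The algorithm of Section~\ref{s:use} loses only constant factors. Explicit masks
with $M = O(b)$ and $c = O(1)$ would put $\TreeEval$ in $\NL$ and give
$\DTIME(t) \subseteq \NSPACE(\sqrt t)$.
Our masks miss these parameters for two reasons. Each of the up to $s+1$ levels
has its own part of the register. Also, the fraction of wrong positions
guaranteed by~\eqref{eq:wrong} shrinks from level to level, which forces both a
fine tag and a large ratio $G$ between consecutive scales.

Our algorithm relies on nondeterminism in an essential way, and it gives no new
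deterministic space bound. We also make no claim of polynomial running time,
since $\pi_x$ is computed by enumerating all seeds.

\newpage
\appendix

\section{Proof of Lemma~\ref{l:code}}
\label{app:code}

Let $\delta = 1/(25 s^2)$. Encode $u \in \mathbb F_2^g$ as $(u, Qu)$, where $Q$
is a $(\kappa - g) \times g$ Toeplitz matrix over $\mathbb F_2$. If $Q$ is chosen
uniformly and $u \ne 0$, then $Qu$ is uniform. So a fixed nonzero word of length
$\kappa$ is a codeword with probability at most $2^{-(\kappa-g)} \le 2^{-g/s}$.

The binary entropy of $\delta$ is at most $2\sqrt\delta = 2/(5s)$, and
$\kappa \le 2g$. Hence at most $2^{4g/(5s)}$ words have weight below
$\delta\kappa$. By the union bound, some $Q$ gives a code with no nonzero word
of such weight. The code is linear, so its distance is at least $\delta\kappa$.

A Toeplitz matrix of this shape is described by $\kappa - 1$ bits. The
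lexicographically first suitable one is found by trying all matrices and all
$u$, in space $O(g + \log s)$.

\section{Proof of Claim~\ref{c:tm}}
\label{app:tm}

Let the machine have $m$ tapes, including the input tape, and let it stay in its
final configuration once it halts. Cut the run into $h = \lceil t/b \rceil$
\emph{phases} of $b$ steps, and cut each tape into \emph{segments} of $b$ cells.
During a phase, a head stays within its \emph{window}, which consists of the
segment where it starts the phase and the two adjacent segments.

The string $w$ predicts, for each phase and each tape, in which of these three
segments the head ends the phase. It has $O(h)$ bits, and the predicted windows
of any phase can be computed from it in space $O(\log t)$.

Give each phase a \emph{record} of $O(b)$ bits. A record is either the failure
symbol, or it lists the state, the head positions within the windows, and the
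contents of the windows at the end of the phase. The record of phase $i$ is
computed from at most $3m+1$ earlier records: that of phase $i-1$ and, for each
segment in its predicted windows, that of the latest earlier phase whose
predicted window contains this segment. Where there is no such phase, the
initial configuration is used instead. If one of these records is the failure
symbol, so is the result. Otherwise we simulate $b$ steps, and return the failure
symbol if some head ends in a segment other than the predicted one.

By induction on $i$, the record of phase $i$ describes the true run if the
predictions for phases $1, \ldots, i$ are correct, and it is the failure symbol
otherwise.

Unfold these dependencies into a tree rooted at phase $h$. It has degree at most
$3m+1$ and height at most $h$. Complete it with dummy nodes whose values are
ignored, and make it binary as in Remark~\ref{r:degree}. The name of a node has
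$O(h)$ bits. From this name and $w$ we can find the corresponding phase and
evaluate the function at the node in space $O(b + h)$.

\end{document}
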